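\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{\mathbf{R}Hom}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\Gpd}{Gpd}
\DeclareMathOperator{\Ggldim}{Ggldim}
\DeclareMathOperator{\Lk}{Lk}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\Z}{\mathbb{Z}}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\title[Serre's question and dualizing modules]{Gorenstein dimension, Serre's question and dualizing modules of groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finitely presented group and $k$ a field. Serre asked whether every $G$-invariant subspace of $\HH^n(G,kG)$ has dimension $0$, $1$ or $\infty$. We use a finite dimensional invariant subspace to embed the trivial module in a module whose projective dimension is controlled by the lower cohomology. This gives an affirmative answer, for all Hopf algebras of type ${\rm FP}_n$ with bijective antipode, when the $j$-th cohomology module has projective dimension at most $j-2$ for $j<n$. The bound is sharp, and the answer in general is negative: for each $n\geq 3$, every representation of a finitely generated group on a finitely generated abelian group occurs as $\HH^n(G,\Z G)$ for a group $G$ with a finite classifying space. Finally, we construct duality groups in all dimensions $n\geq 3$ whose dualizing modules are not free abelian. This answers a question going back to Bieri and Eckmann.
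\end{abstract}

\maketitle
\tableofcontents

\addtocounter{section}{-1}
\section{Introduction}
\noindent
The cohomology of a group $G$ with coefficients in its group ring records the topology of $G$ at infinity. If $G$ has a finite classifying space, it is the compactly supported cohomology of the universal cover. In degree one it counts ends: by the theorem of Hopf and Freudenthal, $\HH^1(G,kG)$ has dimension $0$, $1$ or $\infty$ for every finitely generated group $G$ and every field $k$. In 1974, Farrell \cite{F1} studied the corresponding statement in degree two and recorded the following problem.
\vspace{0.1in}

\noindent {\bf Question} (Serre): Let $G$ be a finitely presented group and $k$ a field. Does every $G$-invariant subspace of $\HH^n(G,kG)$ have dimension $0$, $1$ or $\infty$?
\vspace{0.1in}

\noindent The known results in higher degrees concern the least $n$ with $\HH^n(G,kG)\neq 0$. Farrell \cite{F2} treated this degree under finiteness conditions which include finite cohomological dimension. Margolis \cite[Theorem A]{Ma} gave an affirmative answer in this degree whenever $G$ is countable and $\HH^n(G,kG)$ has countable dimension. He describes the general question as wide open \cite[Question 1.2]{Ma}.

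We obtain a partial affirmative answer through Gorenstein homological algebra. Let $H$ be a Hopf algebra over $k$ with bijective antipode. Ren and Zhu \cite{RZ} showed that a single monomorphism $k\to\Lambda$ bounds the Gorenstein global dimension of $H$ by $\pd_H(\Lambda)$. For groups, such a $\Lambda$ is known as a characteristic module; see \cite{BDT,ET}. Our observation is that a finite dimensional submodule of $\Ext^n_H(k,H)$ produces a monomorphism of this kind, and that the lower cohomology need not vanish for this to be useful. The outcome is the following; see Theorem \ref{thm:positive}. We put $\pd_H(0)=-\infty$.

\begin{thm}\label{thm-1}
Let $n\geq 1$, and let $H$ be a Hopf algebra of type ${\rm FP}_n$ with bijective antipode. Put $E^j=\Ext^j_H(k,H)$, and let $V$ be a nonzero finite dimensional submodule of $E^n$.
\begin{enumerate}
\item If $\pd_H(E^j)\leq j-1$ for all $j<n$, then $\Ggldim(H)=n$ and
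\[\dim V\cdot\dim E^n\leq 1+\sum_{j=1}^{n-1}\dim\Ext_H^{j-1}(E^j,H).\]
\item If $\pd_H(E^j)\leq j-2$ for all $j<n$, then $E^n=V$ and $\dim V=1$.
\end{enumerate}
\end{thm}

Theorem \ref{thm-1} also constrains any counterexample. For a one-ended group of type ${\rm FP}_3$, the answer in degree three can be negative only if $\HH^2(G,kG)$ is not projective. In Section 3 we build groups for which this module has projective dimension exactly one. They settle Serre's question in every degree $n\geq 3$; see Theorem \ref{thm:serre}.

\begin{thm}\label{thm-2}
Let $n\geq 3$, let $Q$ be a finitely generated group, and let $M$ be a $\Z Q$-module which is finitely generated as an abelian group. There is a group $G$ with a finite classifying space of dimension at most $n$, together with an epimorphism $G\to Q$, such that
\[\HH^n(G,\Z G)\cong M\quad\text{and}\quad \HH^n(G,kG)\cong M\otimes_\Z k\]
as $G$-modules, for every field $k$. In particular, $\HH^n(G,kG)$ can have any finite dimension.
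\end{thm}

\noindent For $n=3$ and $V=E^3\neq 0$, these groups satisfy the hypothesis of Theorem \ref{thm-1}(1), and the inequality there is an equality (Proposition \ref{prop:sharp}). Thus $j-2$ cannot be replaced by $j-1$ in Theorem \ref{thm-1}(2).
\vspace{0.1in}

Over the integers there is an equally old problem about the first nonvanishing degree. A group $G$ of type FP is a {\it duality group} of dimension $n$ if $\HH^j(G,\Z G)=0$ for $j\neq n$ and the {\it dualizing module} $D=\HH^n(G,\Z G)$ is torsion-free. In the standard examples, such as torsion-free arithmetic groups, $D$ is free abelian. The next question goes back to the work of Bieri and Eckmann \cite{BE}; see \cite[\S 9]{Bi} and \cite[\S VIII.10]{Br}.
\vspace{0.1in}

\noindent {\bf Question}: Is the dualizing module of a duality group always free abelian?
\vspace{0.1in}

\noindent A nonzero $2$-divisible submodule of $D$ cannot have finite rank (Remark \ref{rk:rank}). In Section 4 we show that it can occur as an induced module; see Theorem \ref{thm:dual}.

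\begin{thm}\label{thm-3}
For every $n\geq 3$ there is a duality group of dimension $n$, with a finite $n$-dimensional classifying space, whose dualizing module is isomorphic as an abelian group to $\Z[\tfrac12]^{(\mathbb N)}\oplus\Z^{(\mathbb N)}$.
\end{thm}

The groups in Theorems \ref{thm-2} and \ref{thm-3} are built geometrically, and the computation of their cohomology does not rely on Theorem \ref{thm-1}. They come from semidirect products of an infinitely generated right-angled Coxeter or Artin group with a free group. Such products appear in the reflection group trick of Davis \cite{D1,D2} and as graph-wreath products in \cite{KM}. Bestvina and Mess \cite{BeM} used right-angled Coxeter groups to obtain torsion in $\HH^3(G,\Z G)$, and Proposition \ref{prop:top} below is a variant, in the top degree, of the computation in \cite{D1}. Section 4 adapts the calculations for finitely generated right-angled Artin groups due to Brady and Meier \cite{BrM}, Jensen and Meier \cite{JM}, and Davis and Okun \cite{DO}. In both sections the new ingredient is the choice of the defining flag complex. We prove nothing about duality groups of dimension two, where the question belongs to Hopf's problem on the freeness of $\HH^2(G,\Z G)$; see \cite{GM}.

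\section{Preliminaries}
\noindent
This section fixes notation and states the results on Hopf algebras, group cohomology and right-angled groups that we quote. Modules are left modules, and dimensions of vector spaces are taken in $\mathbb N\cup\{\infty\}$.
\vspace{0.1in}

\noindent
{\sc I.\ Hopf algebras and Gorenstein dimension.}
Let $H$ be a Hopf algebra over a field $k$ with bijective antipode. We turn right modules into left modules by means of the antipode. This is an equivalence of categories which preserves the regular module and the trivial module. In particular, $\Ext^j_H(M,H)$ is regarded as a left module. Tensor products over $k$ carry the diagonal action. We say that $H$ is of type ${\rm FP}_n$ if $k$ has a projective resolution which is finitely generated in degrees at most $n$.

\begin{lem}\label{lem:tensor}
Let $M$, $N$ and $V$ be $H$-modules, with $V$ finite dimensional.
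\begin{enumerate}
\item $H\otimes N$ is free on any $k$-basis of $N$, and $\pd_H(M\otimes N)\leq\pd_H(M)$.
\item $\Hom_H(M\otimes V,N)\cong\Hom_H(M,N\otimes V^*)$ naturally in $M$ and $N$.
\item $\dim\Ext^j_H(V,H)=\dim V\cdot\dim\Ext^j_H(k,H)$ for all $j$.
\end{enumerate}
\end{lem}

\begin{proof}
Parts (1) and (2) are standard; compare \cite[Lemmas 1.1 and 2.1]{RZ}. If $P_\bullet$ is a projective resolution of $k$, then $P_\bullet\otimes V$ is a projective resolution of $V$. Hence $\Ext^j_H(V,H)\cong\Ext^j_H(k,H\otimes V^*)$ by (2), and $H\otimes V^*$ is free of rank $\dim V$.
\end{proof}

The Gorenstein global dimension $\Ggldim(H)$ is the supremum of the Gorenstein projective dimensions $\Gpd_H(M)$ of all modules. We only need the following property of this dimension \cite[Theorem 2.20]{Hol}:
\begin{equation}\label{eq:holm}
\Gpd_H(M)\leq n\quad\Longrightarrow\quad\Ext^i_H(M,H)=0\ \text{ for all } i>n.
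\end{equation}
The criterion of Ren and Zhu \cite[Proposition 2.4 and Theorem 2.5]{RZ} reads as follows.

\begin{thm}\label{thm:RZ}
If there is a monomorphism of $H$-modules $k\to\Lambda$ with $\pd_H(\Lambda)\leq n$, then $\Gpd_H(M)\leq n$ for every $H$-module $M$.
\end{thm}

\noindent
{\sc II.\ Cohomology with group ring coefficients.}
Let a group $G$ act on a contractible CW-complex $X$ with finitely many orbits of cells, and suppose that each stabilizer $G_c$ fixes its cell $c$ pointwise. We use three standard facts.
\begin{enumerate}
\item[(G1)] If every $G_c$ has a finite classifying space of dimension at most $n-\dim c$, then $G$ has a finite classifying space of dimension at most $n$ \cite[\S 6.1]{Ge}.
\item[(G2)] There is a spectral sequence with $E_1^{pq}=\bigoplus_c\HH^q(G_c,\Z G)$ converging to $\HH^{p+q}(G,\Z G)$, where $c$ runs over the orbits of $p$-cells \cite[\S VII.7]{Br}.
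\item[(G3)] If $G$ permutes the $p$-cells freely, then $\Hom_G(C_p(X),\Z G)$ is naturally the $G$-module $C^p_c(X)$ of finitely supported cochains \cite[Lemma VIII.7.4]{Br}.
\end{enumerate}
Suppose that $G$ has a finite classifying space of dimension at most $n$. Then $\HH^n(G,kG)\cong\HH^n(G,\Z G)\otimes_\Z k$, because the tensor product is right exact. Moreover, the K\"unneth formula gives isomorphisms
\begin{equation}\label{eq:product}
\HH^{j+d}(G\times\Z^d,\Z[G\times\Z^d])\cong\HH^j(G,\Z G)\qquad(j\in\Z),
\end{equation}
where $\Z^d$ acts trivially on the right-hand side.
\vspace{0.1in}

\noindent
{\sc III.\ Right-angled groups.}
A simplicial complex $L$ is {\it flag} if every finite clique of its $1$-skeleton spans a simplex. A subcomplex is {\it full} if it contains every simplex whose vertices it contains. Barycentric subdivisions are flag, and so are coverings of flag complexes.

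Let $L$ be a flag complex. The right-angled Artin group $A_L$ is generated by the vertices of $L$, with the relations $vw=wv$ for adjacent $v$ and $w$. Adding the relations $v^2=1$ gives the right-angled Coxeter group $W_L$. Let $U$ be one of these two groups. It acts on a contractible cube complex $X$ with vertex set $U$, namely the universal cover of the Salvetti complex \cite{Ch} or the Davis complex \cite{D2}. For infinite $L$, contractibility follows by passing to the union over the finite full subcomplexes.

The oriented $j$-cubes of $X$ are written $(u,\sigma)$, where $u\in U$ and $\sigma=[v_1,\dots,v_j]$ is an oriented simplex of $L$, possibly empty. We write $|\sigma|=j$, and we denote by $\sigma_i$ the face omitting $v_i$. Then
\begin{equation}\label{eq:boundary}
\partial(u,\sigma)=\sum_{i=1}^j(-1)^{i-1}\big((uv_i,\sigma_i)-(u,\sigma_i)\big).
\end{equation}
For $A_L$, different elements $u$ give different cubes. For $W_L$, the cube depends only on $\sigma$ and the coset $uW_\sigma$, and $(uv,\sigma)=-(u,\sigma)$ for $v\in\sigma$. If a group $\pi$ acts on $L$, then $U\rtimes\pi$ acts on $X$, where $g\in\pi$ sends $(u,\sigma)$ to $(gug^{-1},g\sigma)$.

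\section{Finite dimensional submodules and Gorenstein dimension}
\noindent
The aim of this section is Theorem \ref{thm-1}. Let $n\geq1$, and let $H$ be a Hopf algebra of type ${\rm FP}_n$ with bijective antipode. Fix a projective resolution $P_\bullet$ of $k$ with $P_j$ finitely generated for $j\leq n$. Put
\[P^j=\Hom_H(P_j,H),\qquad B^j={\rm Im}(P^{j-1}\to P^j),\qquad \Lambda^j=P^j/B^j.\]
Then $P^j$ is projective for $j\leq n$, and $E^j=\Ext^j_H(k,H)$ is a submodule of $\Lambda^j$. We first estimate the homological size of $\Lambda^n$.

\begin{lem}\label{lem:Lambda}
Suppose that $\pd_H(E^j)\leq j-1$ for $0\leq j<n$. Then $\pd_H(\Lambda^n)\leq n$, and
\[\dim\Ext^n_H(\Lambda^n,H)\leq 1+\sum_{j=1}^{n-1}\dim\Ext^{j-1}_H(E^j,H).\]
\end{lem}

\begin{proof}
The hypothesis gives $E^0=0$, so $0\to P^0\to P^1\to\Lambda^1\to0$ is a projective resolution. Since $P_0$ and $P_1$ are reflexive, $\Ext^1_H(\Lambda^1,H)$ is isomorphic as a vector space to the cokernel of $P_1\to P_0$. Hence it has dimension one.

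Now let $1\leq j<n$, and assume that $\pd_H(\Lambda^j)\leq j$. There are exact sequences
\[0\to E^j\to\Lambda^j\to B^{j+1}\to0,\qquad 0\to B^{j+1}\to P^{j+1}\to\Lambda^{j+1}\to0.\]
The first gives $\pd_H(B^{j+1})\leq j$ and an exact sequence
\[\Ext^{j-1}_H(E^j,H)\longrightarrow\Ext^j_H(B^{j+1},H)\longrightarrow\Ext^j_H(\Lambda^j,H).\]
The second gives $\pd_H(\Lambda^{j+1})\leq j+1$ and $\Ext^{j+1}_H(\Lambda^{j+1},H)\cong\Ext^j_H(B^{j+1},H)$. Both assertions follow by induction on $j$.
\end{proof}

\begin{thm}\label{thm:positive}
Let $V$ be a nonzero finite dimensional submodule of $E^n$.
\begin{enumerate}
\item If $\pd_H(E^j)\leq j-1$ for all $j<n$, then $\Ggldim(H)=n$ and
\begin{equation}\label{eq:main}
\dim V\cdot\dim E^n\leq 1+\sum_{j=1}^{n-1}\dim\Ext_H^{j-1}(E^j,H).
\end{equation}
\item If $\pd_H(E^j)\leq j-2$ for all $j<n$, then $E^n=V$ and $\dim V=1$.
\end{enumerate}
\end{thm}

\begin{proof}
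(1) By Lemma \ref{lem:tensor}(2), the inclusion $V\subseteq\Lambda^n$ corresponds to a nonzero map
\[k\longrightarrow\Lambda^n\otimes V^*,\]
which is necessarily a monomorphism. Its target has projective dimension at most $n$, by Lemmas \ref{lem:tensor}(1) and \ref{lem:Lambda}. Theorem \ref{thm:RZ} now gives $\Ggldim(H)\leq n$. Since $E^n\neq0$, equality holds by \eqref{eq:holm}.

Applying \eqref{eq:holm} to the module $\Lambda^n/V$, we see that the restriction map
\[\Ext^n_H(\Lambda^n,H)\longrightarrow\Ext^n_H(V,H)\]
is surjective. The target has dimension $\dim V\cdot\dim E^n$ by Lemma \ref{lem:tensor}(3), and Lemma \ref{lem:Lambda} bounds the dimension of the source. This proves \eqref{eq:main}.

(2) Under this hypothesis, every term of the sum in \eqref{eq:main} is zero.
\end{proof}

Recall that $H$ is AS Gorenstein of dimension $n$ if the regular module has injective dimension $n$, $E^j=0$ for $j\neq n$, and $\dim E^n=1$.

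\begin{cor}\label{cor:AS}
If $E^j=0$ for $j<n$ and $E^n$ has a nonzero finite dimensional submodule, then $H$ is AS Gorenstein of dimension $n$.
\end{cor}

\begin{proof}
By Theorem \ref{thm:positive}, we have $\dim E^n=1$ and $\Ggldim(H)=n$. By \eqref{eq:holm}, $\Ext^i_H(-,H)$ vanishes for $i>n$.
\end{proof}

For group algebras, Corollary \ref{cor:AS} recovers the ${\rm FP}_n$ case of the results of Farrell \cite{F2} and Margolis \cite{Ma}. A similar dimension count for noetherian Hopf algebras, with finite injective dimension as a hypothesis, is in \cite[Lemma 3.2]{BZ}.

\begin{rk}\label{rk:rank}
Let $G$ be a nontrivial duality group with dualizing module $D$, and let $p$ be a prime. Then every nonzero $p$-divisible submodule $D'$ of $D$ has infinite rank. Otherwise Corollary \ref{cor:AS}, applied to $\mathbb QG$, shows that $D$ has rank one. A subgroup of $\mathbb Q$ containing a nonzero $p$-divisible subgroup is $p$-divisible, so $\HH^*(G,\mathbb F_pG)=0$. This is impossible for a group of type FP.
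\end{rk}

\section{Groups with prescribed top cohomology}
\noindent
We now answer Serre's question. The idea is to take a right-angled Coxeter group whose flag complex consists of several surfaces passing through the same vertices. Each surface contributes one class in degree three, and the common vertices force all translates of that class to agree up to sign.

Let $L$ be a locally finite $2$-dimensional simplicial complex. The group $\HH^2_c(L)=\HH^2_c(L;\Z)$ is generated by the classes $[\sigma]$ of the oriented triangles, with one relation for each edge. We call $L$ {\it saturated} if, for every vertex $v$, the classes of the triangles containing $v$ generate $\HH^2_c(L)$ as an abelian group.

\begin{prop}\label{prop:top}
Let $\pi$ be a finitely generated free group, and let $L\to\overline L$ be a regular covering, with deck group $\pi$, of a finite $2$-dimensional flag complex. Suppose that $L$ is saturated. Then $W_L\rtimes\pi$ has a subgroup $G$ of finite index with the following properties.
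\begin{enumerate}
\item $G$ maps onto $\pi$ and has a finite classifying space of dimension at most $3$.
\item $\HH^3(G,\Z G)\cong\HH^2_c(L)$, where $G$ acts on $\HH^2_c(L)$ through $\pi$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $I$ be the vertex set of $\overline L$. Define a homomorphism $W_L\rtimes\pi\to(\Z/2)^I$ by killing $\pi$ and sending each vertex of $L$ to the basis element given by its image in $I$. Let $G$ be the kernel. It contains $\pi$, and so it maps onto $\pi$.

Consider the action of $W_L\rtimes\pi$ on the Davis complex $X$. It has finitely many orbits of cubes. The stabilizer of the vertex $1$ is $\pi$. For $\sigma\neq\emptyset$, the stabilizer of the cube $(1,\sigma)$ is $W_\sigma$, since $\pi$ permutes the simplices of $L$ freely. The vertices of $\sigma$ have distinct images in $I$, so $W_\sigma\cap G=1$. As $G$ is normal, it permutes the cubes of positive dimension freely, and its vertex stabilizers are isomorphic to $\pi$. Now (G1) applies.

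(2) In the spectral sequence (G2), the only term off the row $q=0$ which can be nonzero is $E_1^{0,1}$. Together with (G3), this identifies $\HH^3(G,\Z G)$ with the cokernel of $C^2_c(X)\to C^3_c(X)$.

The group $C^3_c(X)$ is the quotient of $\Z W_L\otimes C^2_c(L)$ by the relations $wv\otimes\sigma=-w\otimes\sigma$ for $v\in\sigma$. If $e$ is an edge of $L$, the $3$-cubes containing the square $(w,e)$ are the cubes $(w,\sigma)$ with $\sigma\supset e$. By \eqref{eq:boundary}, the coboundary of this square is $-w\otimes\delta e$. Therefore
\[\HH^3(G,\Z G)\cong\big(\Z W_L\otimes\HH^2_c(L)\big)\big/\big\langle\, wv\otimes[\sigma]+w\otimes[\sigma]\ \big|\ w\in W_L,\ v\in\sigma\,\big\rangle .\]
Since $L$ is saturated, these relations say exactly that $wv\otimes a=-w\otimes a$ for all $w\in W_L$, all vertices $v$ and all $a\in\HH^2_c(L)$. Let ${\rm sgn}\colon W_L\to\{\pm1\}$ be the character sending each vertex to $-1$. Then $w\otimes a\mapsto{\rm sgn}(w)a$ is an isomorphism of the quotient onto $\HH^2_c(L)$. Under it, $W_L$ acts by ${\rm sgn}$ and $\pi$ acts in the natural way. Finally, ${\rm sgn}$ is trivial on $G\cap W_L$.
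\end{proof}

It remains to construct saturated complexes. We start with a union of tori.

\begin{lem}\label{lem:tori}
Let $r\geq1$, and let $m>7^{2r}$ be a prime. There is a $2$-dimensional flag complex $Z$ with $m$ vertices, each of valence $6r$, which is a union of triangulated tori $T_1,\dots,T_r$ such that every $T_i$ contains all the vertices and no two of them share an edge.
\end{lem}

\begin{proof}
Let $e_1,f_1,\dots,e_r,f_r$ be a basis of $\Z^{2r}$. Put $S_i=\{\pm e_i,\pm f_i,\pm(e_i+f_i)\}$ and $S=\bigcup_iS_i$. Let $\rho\colon\Z^{2r}\to\Z/m$ send the basis to $1,7,\dots,7^{2r-1}$. A sum of at most three elements of $S$ has all its coordinates in $[-3,3]$. Hence it lies in the kernel of $\rho$ only if it is zero.

Let $Z$ be the flag complex on the Cayley graph of $\Z/m$ with respect to $\rho(S)$. Give an edge the colour $i$ if it comes from $S_i$. Three elements of $S$ with sum zero lie in the same $S_i$, so every clique has a single colour. The map $\rho$ sends $\Z e_i\oplus\Z f_i$ onto $\Z/m$. Thus the graph of colour $i$ is the quotient of the $1$-skeleton of the standard triangulation of the plane by a lattice, and its closed paths of length at most three lift to closed paths. Its cliques therefore form a triangulated torus $T_i$.
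\end{proof}

\begin{ex}\label{ex:simple}
We have $\HH^2(Z)\cong\Z^r$, where each triangle of $T_i$ represents the $i$-th basis vector up to sign. Hence $Z$ is saturated. By Proposition \ref{prop:top} with $\pi=1$, the commutator subgroup $G$ of $W_Z$ satisfies $\HH^3(G,kG)\cong k^r$ for every field $k$. For $r=2$ this is already a counterexample to Serre's question.
\end{ex}

\begin{prop}\label{prop:realize}
Let $\pi$ be a finitely generated free group, and let $M$ be a $\Z\pi$-module which is finitely generated as an abelian group. There is a covering $L\to\overline L$ as in Proposition \ref{prop:top} such that $L$ is saturated and $\HH^2_c(L)\cong M$ as $\Z\pi$-modules.
\end{prop}

\begin{proof}
Let $a_1,\dots,a_r$ generate $M$ as an abelian group, with $r\geq1$. As a $\Z\pi$-module, $M$ has a finite presentation on these generators: take finitely many additive defining relations, and express the images of the $a_i$ under the free generators of $\pi$ and their inverses. Write the relations as
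\[\sum_{i=1}^r\sum_{g\in\pi}n_{jig}\,ga_i=0\qquad(1\leq j\leq s).\]

{\it Step 1.} Take a wedge of circles with fundamental group $\pi$, and add loops $y_1,\dots,y_s$ at its vertex. For each $i$, attach a $2$-cell $c_i$ along the product of the words $g^{-1}y_j^{\,n_{jig}}g$ with $n_{jig}\neq0$, taken in any order. Call the result $K$. Let $\widetilde K$ be its $\pi$-cover defined by killing the $y_j$. For the lifts at the base vertex we have
\[\partial\tilde c_i=\sum_{j,g}n_{jig}\,g^{-1}\tilde y_j.\]
So the coboundary of $\tilde y_j$ is $\sum_{i,g}n_{jig}\,g\tilde c_i$, and the edges over the original wedge have coboundary zero. Hence $\HH^2_c(\widetilde K)\cong M$, with $\tilde c_i$ corresponding to $a_i$.

{\it Step 2.} In a $2$-dimensional flag complex, call the union of two triangles a {\it rhombus} if they share an edge which lies in no other triangle. To {\it open} the rhombus is to delete this edge and the two triangles. The resulting complex is flag. The four sides of the rhombus form a full subcomplex of it, because the second diagonal would have produced a clique with four vertices.

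Subdivide $K$ to a flag complex which is fine enough to have a rhombus $R_i$ in the interior of each $c_i$. Take $Z$ as in Lemma \ref{lem:tori}. Its valence does not depend on $m$. So for large $m$ we can choose rhombi $R_i'\subseteq T_i$, and an injection $\phi$ from the vertices of $K$ to those of $Z$, such that
\begin{enumerate}
\item[(a)] $\phi$ maps the boundary of $R_i$ isomorphically onto the boundary of $R_i'$;
\item[(b)] if two distinct vertices of $K$ do not lie on the same $R_i$, their images are at distance at least $3$ in the $1$-skeleton of $Z$.
\end{enumerate}
Open all the $R_i$ and $R_i'$ to obtain flag complexes $K^\circ$ and $Z^\circ$. Let $\overline L=K^\circ\cup Z^\circ$, where the vertices of $K^\circ$ and the sides of the rhombi are identified by $\phi$.

By (b), the only edges of $Z^\circ$ joining two vertices of $K^\circ$ are sides of the rhombi. So $\overline L$ is a simplicial complex, and a clique whose vertices lie in $K^\circ$ is a clique of $K^\circ$. Consider a clique with a vertex $w$ outside $K^\circ$. Its vertices in $K^\circ$ are adjacent to $w$ in $Z^\circ$. By (b), any two of them lie on the same rhombus, and so the edge between them is a side. Hence the clique lies in $Z^\circ$. This shows that $\overline L$ is flag.

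{\it Step 3.} Choose a lift $\tilde v\in\widetilde K$ of each vertex $v$ of $K$, lifting the vertices of $R_i$ into $\tilde c_i$. Let $\widetilde K^\circ$ be the preimage of $K^\circ$. Form
\[L=\widetilde K^\circ\cup(\pi\times Z^\circ)\]
by identifying $g\tilde v$ with $(g,\phi(v))$, and by identifying the corresponding sides of the rhombi. Then $L\to\overline L$ is a regular covering with deck group $\pi$.

The group $\HH^2_c$ of a $2$-complex depends only on the incidences between edges and triangles, so it is unchanged when vertices are identified. Up to such identifications, $L$ is obtained from $\widetilde K$ by replacing each $2$-cell $g\tilde c_i$ by its connected sum with the torus $\{g\}\times T_i$. This is a connected orientable surface with the same attaching map. Its interior edges make all its coherently oriented triangles cohomologous, and the remaining edges give the same relations as in $\widetilde K$. Hence $\HH^2_c(L)\cong M$, and each remaining triangle of $\{g\}\times T_i$ represents $\pm ga_i$.

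Every vertex of $L$ lies in some $\{g\}\times Z^\circ$. For each $i$, at least four of the six triangles of $\{g\}\times T_i$ at this vertex remain in $L$. Since $ga_1,\dots,ga_r$ generate $M$ as an abelian group, $L$ is saturated.
\end{proof}

\begin{thm}\label{thm:serre}
Let $n\geq 3$, let $Q$ be a finitely generated group, and let $M$ be a $\Z Q$-module which is finitely generated as an abelian group. There is a group $G$ with a finite classifying space of dimension at most $n$, together with an epimorphism $G\to Q$, such that $\HH^n(G,\Z G)\cong M$ and $\HH^n(G,kG)\cong M\otimes_\Z k$ as $G$-modules, for every field $k$.
\end{thm}

\begin{proof}
Choose a finitely generated free group $\pi$ mapping onto $Q$. Propositions \ref{prop:realize} and \ref{prop:top} give the integral statement for $n=3$. For larger $n$, take the product with $\Z^{n-3}$ and use \eqref{eq:product}. The statement over $k$ follows by base change in the top degree.
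\end{proof}

For instance, $Q={\rm SL}_r(\Z)$ and $M=\Z^r$ give a group for which $\HH^n(G,kG)$ is an irreducible representation of dimension $r$ over every field. To finish the section, we compare these groups with Theorem \ref{thm:positive}.

\begin{prop}\label{prop:sharp}
Let $G$ have a finite classifying space of dimension $3$. Put $H=kG$ and $E^j=\HH^j(G,kG)$, and suppose that $\dim E^3=r$ with $1\leq r<\infty$. Then
\[E^0=E^1=0,\qquad \pd_H(E^2)\leq1,\qquad \dim\Ext^1_H(E^2,H)=r^2-1.\]
Hence \eqref{eq:main} is an equality for $V=E^3$, and $r=1$ if and only if $E^2$ is projective.
\end{prop}

\begin{proof}
The group $G$ is infinite, torsion-free and not cyclic. In particular, $E^0=0$. If $E^1\neq0$, then $G$ is a nontrivial free product $G_1*G_2$ by Stallings' theorem \cite{St}. The factors are retracts of $G$, so they are of type FP. Then $E^3\cong\bigoplus_i\HH^3(G_i,kG_i)\otimes_{kG_i}kG$, which is zero or infinite dimensional. Thus $E^1=0$.

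Take $P_\bullet$ to be a finite free resolution of $k$ of length three. There is a triangle
\[E^2[-2]\longrightarrow P^\bullet\stackrel{q}{\longrightarrow}E^3[-3]\longrightarrow E^2[-1]\]
in the derived category, with $q\neq0$. The module $E^3$ has the finite free resolution $P_\bullet\otimes E^3$, so all terms of the triangle are perfect. The functor $\RHom_H(-,H)$ is a duality on perfect complexes. It therefore sends $q$ to a nonzero morphism $\RHom_H(E^3,H)[3]\to k$. The source has no cohomology in positive degrees, so the induced map $\Ext^3_H(E^3,H)\to k$ is nonzero.

The long exact sequence of the dual triangle contains
\[0\to\Ext^1_H(E^2,H)\to\Ext^3_H(E^3,H)\to k\to\Ext^2_H(E^2,H)\to0,\]
and it shows that $\Ext^i_H(E^2,H)=0$ for $i\geq3$. Hence $\Ext^2_H(E^2,H)=0$ as well, and $\dim\Ext^1_H(E^2,H)=r^2-1$ by Lemma \ref{lem:tensor}(3). The remaining assertions follow, because the projective dimension of a nonzero perfect module $N$ is the largest $i$ with $\Ext^i_H(N,H)\neq0$.
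\end{proof}

\section{A duality group whose dualizing module is not free}
\noindent
For the second question all the lower cohomology has to vanish. We achieve this by passing from Coxeter groups to Artin groups.

Triangulate the M\"obius band so that its boundary $C$ and its core circle $C'$ are polygons with the same number of edges. Let $L_0$ be the barycentric subdivision. It is flag, and $C\sqcup C'$ is a full subcomplex. Orient the circles so that $[C]=2[C']$ in $\HH_1(L_0)$, and fix an orientation preserving simplicial isomorphism $\theta\colon C\to C'$. Our group is the HNN extension
\begin{equation}\label{eq:G}
G=\big\langle\,A_{L_0},\,t\ \big|\ tvt^{-1}=\theta(v)\text{ for each vertex }v\text{ of }C\,\big\rangle .
\end{equation}
The groups $A_C$ and $A_{C'}$ are retracts of $A_{L_0}$. The Salvetti complexes of $A_{L_0}$ and $A_C$ have dimensions three and two. The associated graph of spaces is therefore a finite $3$-dimensional classifying space for $G$.

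Put $\pi=\langle t\rangle$. Let $L=\bigcup_{i\in\Z}t^iL_0$, where $t^{i+1}C$ is glued to $t^iC'$ by $\theta$. Comparing presentations, we see that $G=A_L\rtimes\pi$.

\begin{lem}\label{lem:L}
$L$ is a locally finite flag complex, and $\pi$ permutes its nonempty simplices freely with finitely many orbits. Moreover:
\begin{enumerate}
\item $\widetilde\HH_j(L)=0$ for $j\neq1$, and $\HH_1(L)\cong\Z\pi/(1-2t)$.
\item The link of each vertex is a nonempty connected graph, and the link of each edge is nonempty.
\end{enumerate}
\end{lem}

\begin{proof}
A clique with a vertex off the circles $t^iC$ lies in a single band. Any other clique lies in a single circle, since $C\sqcup C'$ is full in $L_0$. So $L$ is flag. The statements on the action are clear, and $L$ is connected. The Mayer--Vietoris sequence for the chain of bands is
\[0\longrightarrow\HH_2(L)\longrightarrow\Z\pi\otimes\HH_1(C)\longrightarrow\Z\pi\otimes\HH_1(L_0)\longrightarrow\HH_1(L)\longrightarrow0.\]
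The middle map sends $[C]$ to $(2-t^{-1})[C']$, which gives (1). The link of a vertex off the circles is a circle. The link of a vertex on one of the circles is a circle with an arc attached at two points. Every edge lies in a triangle, so (2) holds.
\end{proof}

For a vertex $v$ and a simplex $\sigma$ of $L$, put $x_v=v-1$ and $x_\sigma=\prod_{v\in\sigma}x_v$ in $\Z G$. The factors commute, and $x_\emptyset=1$. Let $A_\sigma\cong\Z^{|\sigma|}$ be the subgroup generated by the vertices of $\sigma$. We filter $\Z G$ by the right ideals
\[F_p(\sigma)=\sum_{\tau\subseteq\sigma,\ |\tau|\leq p}x_{\sigma\setminus\tau}\,\Z G\qquad(p\geq0).\]
Thus $F_0(\sigma)=x_\sigma\Z G$, and $F_p(\sigma)=\Z G$ for $p\geq|\sigma|$. Note also that $\Z G/\sum_{v\in\tau}x_v\Z G=\Z[A_\tau\backslash G]$.

\begin{lem}\label{lem:filtration}
Left multiplication by $x_\sigma$ is injective on $\Z G$. For $p\geq1$, left multiplication by the elements $x_{\sigma\setminus\tau}$ induces an isomorphism
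\[\bigoplus_{\tau\subseteq\sigma,\ |\tau|=p}\Z[A_\tau\backslash G]\ \stackrel{\cong}{\longrightarrow}\ F_p(\sigma)/F_{p-1}(\sigma).\]
\end{lem}

\begin{proof}
Since $\Z G$ is a free left $\Z A_\sigma$-module, it suffices to prove the statements with $G$ replaced by $A_\sigma$. The first holds because $\Z A_\sigma$ is a domain. The decompositions $\Z[v^{\pm1}]=\Z\oplus x_v\Z[v^{\pm1}]$ give
\[\Z A_\sigma=\bigoplus_{\tau\subseteq\sigma}x_{\sigma\setminus\tau}\,\Z A_{\sigma\setminus\tau},\]
and $F_p(\sigma)$ is the sum of the terms with $|\tau|\leq p$. The map in the statement is well defined, since $x_{\sigma\setminus\tau}x_v\in F_{p-1}(\sigma)$ for $v\in\tau$. It carries $\Z[A_\tau\backslash A_\sigma]=\Z A_{\sigma\setminus\tau}$ isomorphically onto the term indexed by $\tau$.
\end{proof}

\begin{prop}\label{prop:cohomology}
We have $\HH^j(G,\Z G)=0$ for $j\neq3$, and there is an exact sequence
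\[0\longrightarrow\Z G/(1-2t)\Z G\longrightarrow\HH^3(G,\Z G)\longrightarrow F\longrightarrow0\]
in which $F$ is a free abelian group of countably infinite rank.
\end{prop}

\begin{proof}
{\it Step 1.} Let $\widetilde C_\bullet(L)$ be the augmented chain complex of $L$. By \eqref{eq:boundary}, the chain complex $Y$ of the contractible cube complex of $A_L$ is
\[Y_j=\Z G\otimes_{\Z\pi}\widetilde C_{j-1}(L),\qquad\partial(g\otimes\sigma)=\sum_i(-1)^{i-1}gx_{v_i}\otimes\sigma_i.\]
It is quasi-isomorphic to $\Z$, and $Y_j$ is a free $\Z G$-module for $j\geq1$. Let $Y'$ be the same graded module, with the differential induced by that of $\widetilde C_\bullet(L)$. Since $x_{v_i}x_{\sigma_i}=x_\sigma$, the formula
\[\mu(g\otimes\sigma)=gx_\sigma\otimes\sigma\]
defines a $G$-linear chain map $\mu\colon Y\to Y'$. It is the identity in degree zero.

By Lemma \ref{lem:L}(1), the only homology of $Y'$ is $\Z G\otimes_{\Z\pi}\HH_1(L)$, in degree two. Left multiplication by $1-2t$ is injective on $\Z G$. Hence
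\begin{equation}\label{eq:Yprime}
\HH^j\big(\RHom_G(Y',\Z G)\big)\cong
\begin{cases}\Z G/(1-2t)\Z G,& j=3,\\ 0,& j\neq3.\end{cases}
\end{equation}

{\it Step 2.} Put $N=\Hom_G(Y/Y_0,\Z G)$. For $j\geq1$, an element of $N^j$ is a $\pi$-equivariant alternating function $f$, with values in $\Z G$, on the oriented simplices with $j$ vertices. The differential and the map induced by $\mu$ are
\[(\delta f)(\sigma)=\sum_i(-1)^{i-1}x_{v_i}f(\sigma_i),\qquad(\mu^*f)(\sigma)=x_\sigma f(\sigma).\]
Let $F_pN$ consist of the functions with $f(\sigma)\in F_p(\sigma)$ for all $\sigma$. This is a subcomplex, since $x_{v_i}F_p(\sigma_i)\subseteq F_p(\sigma)$. We have $F_3N=N$. By Lemma \ref{lem:filtration}, $\mu^*$ maps $\Hom_G(Y'/Y'_0,\Z G)$ isomorphically onto $F_0N$.

As $\mu$ is the identity in degree zero, its cone is quasi-isomorphic to the cone of $Y/Y_0\to Y'/Y_0'$. This is a map of bounded complexes of free modules. We obtain a triangle
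\begin{equation}\label{eq:triangle}
\RHom_G(Y',\Z G)\longrightarrow\RHom_G(\Z,\Z G)\longrightarrow N/F_0N\longrightarrow .
\end{equation}

{\it Step 3.} Let $1\leq p\leq3$. By Lemma \ref{lem:filtration} and the freeness of the $\pi$-action, an element $f$ of $F_pN/F_{p-1}N$ is the same as a $\pi$-equivariant family of components $f_\tau(\sigma)\in\Z[A_\tau\backslash G]$, indexed by $\tau\subseteq\sigma$ with $|\tau|=p$ and alternating in $\sigma$. For $\tau\subseteq\sigma_i$ we have $x_{v_i}x_{\sigma_i\setminus\tau}=x_{\sigma\setminus\tau}$. Therefore
\[(\delta f)_\tau(\sigma)=\sum_{v_i\notin\tau}(-1)^{i-1}f_\tau(\sigma_i).\]
If the vertices of $\tau$ are listed last, this is the simplicial coboundary in the link of $\tau$. It follows that
\[F_pN/F_{p-1}N\cong\bigoplus_\tau\widetilde C^{\,\bullet-p-1}\big(\Lk\tau;\,\Z[A_\tau\backslash G]\big),\]
where $\tau$ runs over representatives of the $\pi$-orbits of simplices with $p$ vertices.

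By Lemma \ref{lem:L}(2), $\Lk\tau$ is a finite connected graph for $p=1$, a nonempty finite set for $p=2$, and empty for $p=3$. In each case its reduced cohomology is free abelian and concentrated in degree $2-p$. So the cohomology of $F_pN/F_{p-1}N$ is free abelian and concentrated in degree three. The same then holds for $N/F_0N$. The group $F=\HH^3(N/F_0N)$ is countable, and the term $p=3$ shows that it has infinite rank. The proposition now follows from \eqref{eq:Yprime} and \eqref{eq:triangle}.
\end{proof}

\begin{thm}\label{thm:dual}
Let $G$ be the group \eqref{eq:G}, and let $n\geq3$. Then $G\times\Z^{n-3}$ is a duality group of dimension $n$ with a finite $n$-dimensional classifying space. As an abelian group, its dualizing module is isomorphic to $\Z[\tfrac12]^{(\mathbb N)}\oplus\Z^{(\mathbb N)}$. In particular, it is not free.
\end{thm}

\begin{proof}
By \eqref{eq:product}, it suffices to treat $n=3$. The left $\Z\pi$-module $\Z G$ is free of countably infinite rank, and $\Z\pi/(1-2t)\cong\Z[\tfrac12]$. Hence $\Z G/(1-2t)\Z G\cong\Z[\tfrac12]^{(\mathbb N)}$ as abelian groups. The sequence in Proposition \ref{prop:cohomology} splits over $\Z$, because $F$ is free. So $\HH^3(G,\Z G)$ has the stated form, and it is torsion-free. The cohomology in all other degrees vanishes, and $G$ has a finite $3$-dimensional classifying space. Thus $G$ is a duality group of dimension three.
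\end{proof}

\end{document}
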